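\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bphi}{\bar\varphi}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\List}{List}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\main}{main}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\near}{near}
\DeclareMathOperator{\far}{far}
\DeclareMathOperator{\act}{act}

\title{Firefighting Beyond Trees:\\ A Polylogarithmic Approximation for Fire Containment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Resource Minimization for Fire Containment (RMFC), a fire spreads from a root through a graph, one edge per time step, and $B$ vertices may be protected in each step. The task is to find the smallest $B$ that keeps a given set of terminals from burning. On trees, the approximability of RMFC is now settled. On general graphs, the best known factor has remained $O(\sqrt n)$, while only constant factors have been ruled out.

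We give a polylogarithmic approximation for RMFC on all undirected graphs, and a $2^{O(\sqrt{\log n\log\log n})}$-approximation on all directed graphs. Both algorithms run in expected polynomial time. The natural LP has a polynomial integrality gap, so we instead relax the arrival times of the fire. Our main tool is a recursive rounding procedure that produces many nearly disjoint cuts. It replaces level sets by random staircases, and each level of the recursion loses only a factor $1+o(1)$.
\end{abstract}

\section{Introduction}

Hartnell's firefighter model~\cite{Hartnell} describes the containment of a spreading process with resources that become available over time. Its algorithmic theory is well developed on trees. This paper is about arbitrary graphs.

An instance of \emph{Resource Minimization for Fire Containment (RMFC)} consists of a graph $G=(V,E)$ on $n$ vertices, a root $r$, and terminals $\Gamma\subseteq V\setminus\{r\}$. At time $0$ only $r$ burns. In each step $1,2,\dots$ we may protect up to $B$ vertices that are not burning, and then the fire spreads to all unprotected (out-)neighbors of burning vertices. Both states are permanent. We seek the smallest budget $B$, denoted by $B_{\OPT}$, for which all terminals can be saved.

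Even on trees, it is NP-hard to decide whether $B_\OPT=1$~\cite{KM}. Chalermsook and Chuzhoy~\cite{CC} obtained an $O(\log^* n)$-approximation for trees, which matches the integrality gap of the natural linear program (LP). Adjiashvili, Baggio and Zenklusen~\cite{ABZ} overcame this gap and obtained a $12$-approximation. After an improvement by Rahgoshay and Salavatipour~\cite{RS}, Blauth, N\"obel and Zenklusen~\cite{BNZ} reached the optimal factor $2$.

Much less is known beyond trees. Anshelevich, Chakrabarty, Hate and Swamy~\cite{ACHS} gave an $O(\sqrt n)$-approximation for general graphs, and to our knowledge no better factor has been published. Directed layered graphs admit an $O(\log n)$-approximation~\cite{ACHS,CC}. Lee~\cite{Lee} excluded every constant factor on undirected graphs, assuming a variant of the Unique Games Conjecture. It was thus open whether the approximability of RMFC is polynomial in $n$ or far smaller.

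Trees and directed layered graphs share a feature on which the algorithms for them rely: the time at which the fire can reach a vertex does not depend on the strategy. In a general graph, a good strategy may spend most of its effort on \emph{delaying} the fire, in order to earn the budget for a large cut later. We show that such delays can be approximated well.

\subsection{Our results}

Our main result is the following.

\begin{theorem}\label{thm:undirected}
There is an $O(\log^{41} n)$-approximation for RMFC on undirected graphs.
\end{theorem}

We have not tried to optimize the exponent. By~\cite{Lee}, a constant factor is not to be expected. For directed graphs we obtain a factor $n^{o(1)}$.

\begin{theorem}\label{thm:directed}
There is a $2^{O(\sqrt{\log n\log\log n})}$-approximation for RMFC on directed graphs.
\end{theorem}

Both algorithms are randomized. They always achieve the stated factor, and their expected running time is polynomial. We do not know whether directed graphs admit a polylogarithmic factor.

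We first reduce RMFC to the construction of \emph{barriers}, which are small vertex sets that delay the fire by a prescribed amount. Barriers are built recursively, over the scale of the delay and over the probability with which the relaxation produces it. For directed graphs, each level of the recursion loses a polylogarithmic factor, and balancing the parameters gives Theorem~\ref{thm:directed}.

For Theorem~\ref{thm:undirected} these losses must not multiply. We achieve this with two ideas. First, near a suitable center, we write the arrival time as a sum of two simpler functions. We approximate a level set of the sum by a randomly shifted staircase made of level sets of the two summands. This step is almost lossless. Second, all branches of the recursion take their centers from the same short lists. This limits how often one protected vertex of the optimum is charged, and it keeps the relaxation polynomial in size.

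\subsection{Further related results}

The problem of maximizing the number of saved vertices has a PTAS on trees~\cite{ABZ}, but is NP-hard to approximate within $n^{1-\epsilon}$ on general graphs~\cite{ACHS}. Algorithms for RMFC on trees also underlie bicriteria results for non-uniform $k$-center~\cite{CGK,BNZ,BP}. We refer to~\cite{FM} for a survey of the model.

Delaying a fire is closely related to length-bounded cuts. For the vertex version, Baier et al.~\cite{Baier} gave an $O(\sqrt n)$-approximation and a matching integrality gap, and Lee~\cite{Lee} excluded constant bicriteria factors under the Unique Games Conjecture.

Several of our tools are standard. Grouping time steps by powers of two is the compression idea of~\cite{ABZ}. Lemma~\ref{lem:lists} is a form of ball carving with random radii~\cite{LS,Bartal,CKR}. Our relaxations are in the spirit of Sherali and Adams~\cite{SA}, and the way we adapt one of them to its own solution is a variant of round-or-cut~\cite{CFLP}. The functional $\tp_a$ in Section~\ref{sec:overDir} is the conditional value at risk~\cite{RU}.

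\subsection{Organization of the paper}

Section~\ref{sec:prelim} discusses the natural LP and fixes notation. Section~\ref{sec:overview} presents the reduction to barriers and both algorithms. The remaining proofs are in Section~\ref{sec:barriers} for the common tools, in Section~\ref{sec:dir} for directed graphs, and in Section~\ref{sec:undir} for undirected graphs. Appendix~\ref{apx:gap} contains the integrality gap example.

\section{The classic LP relaxation and preliminaries}\label{sec:prelim}

We assume that $\Gamma\ne\emptyset$ and that all vertices are reachable from $r$, and we write $V'=V\setminus\{r\}$. For $S\subseteq V'$ and $v\in V'$, let $d_S(v)$ be the length of a shortest $r$-$v$ path that contains no vertex of $S\setminus\{v\}$. If $S$ is the set of vertices that are eventually protected, then $v\in S$ has to be protected by time $d_S(v)$. Hence budget $B$ suffices if and only if there is a \emph{$B$-feasible} set, that is, a set $S\subseteq V'$ with
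\[
d_S(v)=\infty\quad\forall v\in\Gamma\setminus S,\qquad
|\{v\in S\mid d_S(v)\le t\}|\le Bt\quad\forall t\in\mathbb Z_{\ge1}.
\]
The vertices of such a set can be protected in order of increasing $d_S$.

The natural LP has a variable $z(v,t)\ge0$ for protecting $v$ at time $t$. It minimizes $B$ subject to $\sum_v z(v,t)\le B$ for all $t$, and $\sum_{h=1}^{\ell}\sum_{t\le h}z(v_h,t)\ge1$ for every path $r,v_1,\dots,v_\ell$ with $v_\ell\in\Gamma$. An adaptation of the usual gap example for length-bounded cuts~\cite{Baier} shows that this LP is too weak for our purposes.

\begin{lemma}\label{lem:gap}
The natural LP has integrality gap $\Omega(n^{1/6})$ on undirected graphs.
\end{lemma}

Logarithms have base $2$, and $[k]=\{1,\dots,k\}$. Let $N$ be the smallest power of two that is at least $n^2$ and at least a sufficiently large absolute constant, and put
\[
\lambda=\log N .
\]
All constants hidden in $O(\cdot)$ are absolute. Thus a quantity that is $O(\lambda^{-3})$ may be assumed to be at most $\lambda^{-2}$.

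Both algorithms use the following way of choosing centers.

\begin{lemma}\label{lem:lists}
Let $P$ be an ordered set with $|P|\le N$, let $C\subseteq P$, and let $t\colon P\times C\to\mathbb Q$. In expected polynomial time one can find integers $k_c\in[0,3\lambda]$ for $c\in C$ such that for every $p\in P$ the set
\[
\List(p)=\{c\in C\mid t(p,c)\le k_c+3,\ \text{and } t(p,c')>k_{c'}\text{ for all $c'\in C$ before $c$}\}
\]
has at most $16\lambda$ elements.
\end{lemma}

\section{Overview of techniques and algorithms}\label{sec:overview}

\subsection{Reduction to barriers}

We record arrival times on an ordered set $P$ of \emph{points}. Each vertex $v$ has a set $\In(v)$ of entry points and a set $\Out(v)$ of exit points. There is a special point $p_\Gamma$.
\begin{itemize}[nosep]
\item If $G$ is undirected, then $P=E\cup\{p_\Gamma\}$. We set $\In(v)=\Out(v)=P_v$, where $P_v$ consists of the edges at $v$, together with $p_\Gamma$ if $v\in\Gamma$.
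\item If $G$ is directed, then $P=V'\cup\{p_\Gamma\}$. We set $\In(v)=\{v\}$ for $v\in V'$. The set $\Out(v)$ consists of the out-neighbors of $v$ in $V'$, together with $p_\Gamma$ if $v\in\Gamma$.
\end{itemize}
A \emph{walk} of length $t$ is a sequence $p_0,v_1,p_1,\dots,v_t,p_t$ with $v_h\in V'$, $p_{h-1}\in\In(v_h)$ and $p_h\in\Out(v_h)$. It \emph{avoids} $S$ if no $v_h$ lies in $S$. A path $r,v_1,\dots,v_t$ in $G$ yields a walk with vertices $v_1,\dots,v_t$ from $\Out(r)$ to any point of $\Out(v_t)$.

Let $S^*$ be $B$-feasible. In the undirected case, let $f^*(e)$ be the distance in $G-S^*$ from $r$ to the closer endpoint of $e$, where vertices of $S^*$ are at distance $\infty$. In the directed case, let $f^*(v)=d_{S^*}(v)-1$. In both cases $f^*(p_\Gamma)=\infty$. For $i\in[\lambda]$, let $f^*_i=\min\{f^*,2^i\}$, and let $x^*_i$ be the characteristic vector of $\{v\in S^*\mid d_{S^*}(v)\le2^i\}$. Then for $v\in V'$,
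\begin{equation}\label{eq:lip}
x_i^*(v)=0\quad\Longrightarrow\quad f_i^*(q)\le f_i^*(p)+1\qquad\forall p\in\In(v),\ q\in\Out(v).
\end{equation}
Indeed, for $v\notin S^*$ this already holds for $f^*$, and for $v\in S^*$ with $d_{S^*}(v)>2^i$ we have $f_i^*=2^i$ on $\In(v)$.

Both of our relaxations have variables $\mu_i\in[0,1]^P$ and $x_i\in[0,1]^{V'}$, which stand for $f_i^*/2^i$ and $x_i^*$. They contain the valid constraints
\begin{equation}\label{eq:base}
\mu_i=0\text{ on }\Out(r),\qquad \mu_i(p_\Gamma)=1,\qquad \mu_1\ge\mu_2\ge\dots\ge\mu_\lambda,\qquad \sum_{v}x_i(v)\le B2^i .
\end{equation}
Let $X_i=\{p\mid\mu_i(p)\le (i-1)/\lambda\}$ and $Y_i=\{p\mid\mu_i(p)\ge i/\lambda\}$. A \emph{$(\beta,\gamma)$-barrier for $i$} is a set $S_i\subseteq V'$ with $|S_i|\le\beta B2^i$ such that every walk from $X_i$ to $Y_i$ that avoids $S_i$ has length at least $2^i/\gamma$. If $2^i\le\gamma$, the empty set qualifies.

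\begin{lemma}\label{lem:barriers}
Let $1\le\gamma<\sqrt N$. Given a solution to~\eqref{eq:base} and a $(\beta,\gamma)$-barrier for every $i\in[\lambda]$, one can efficiently find a $\lceil4\beta\gamma B\rceil$-feasible set.
\end{lemma}

We try $B=1,\dots,n$ and use the first value for which we find a solution to the relaxation, so that $B\le B_\OPT$. It suffices to bound the expected size of a barrier, because we can repeat its construction until the size is at most twice that bound.

\subsection{Overview of the algorithm for directed graphs}\label{sec:overDir}

For each $i$ and each set of at most three points, the relaxation has a probability distribution on the labelings $f$ of these points by $\{0,\dots,2^i\}$. For fixed $i$ the distributions must have consistent marginals. We impose~\eqref{eq:base}, $\mu_i(p)=\EE[f(p)]/2^i$, and $\Pr[f(q)>f(v)+1]\le x_i(v)$ for $v\in V'$ and $q\in\Out(v)$. This LP has polynomial size, and by~\eqref{eq:lip} it is feasible for $B=B_\OPT$.

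Fix $i$ and let $\bar x=x_i+1/N$. Put $M=2^{\lceil\sqrt{\lambda\log\lambda}\rceil}$ and $K=24\lambda M$. For a random variable $Z\ge0$ and $a\in(0,1]$, let
\[
\tp_a(Z)=\max\{\EE[ZW]\mid 0\le W\le1/a,\ \EE[W]=1\}
\]
be the mean of the largest $a$-fraction of its outcomes. For integers $j,k\ge0$ define
\[
\rho_{j,k}(p,q)=K^{-j}\,\tp_{K^{-k}}\bigl(\min\{(f(q)-f(p))^+,K^{j+2}\}\bigr).
\]
The third item below drives the recursion. Two points that are separated at one scale are far apart either at a smaller scale or at a smaller probability.

\begin{lemma}\label{lem:rho}\leavevmode
\begin{enumerate}[nosep,label=(\roman*)]
\item $\rho_{j,k}(p,p)=0$, and $\rho_{j,k}$ satisfies the directed triangle inequality.
\item $\rho_{j,k}(v,q)\le1+K^{k+2}\bar x(v)$ for $v\in V'$ and $q\in\Out(v)$.
\item If $j\ge1$ and $\rho_{j,k}(p,q)\ge1$, then $\max\{\rho_{j-1,k}(p,q),\rho_{j,k+1}(p,q)\}\ge K/2$.
\end{enumerate}
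\end{lemma}

The following procedure receives $U\subseteq V'$ and sets $X,Y\subseteq P$ with $\rho_{j,k}\ge1$ on $X\times Y$.

\medskip\noindent\textbf{Algorithm $\Sep(j,k,X,Y,U)$.}
\begin{enumerate}[nosep]
\item If $j=0$, return $\emptyset$. Otherwise let $S_0=\{v\in U\mid K^{k+3}\bar x(v)\ge1\}$.
\item Let $\rho^1=\rho_{j-1,k}$ and $\rho^2=\rho_{j,k+1}$. Apply Lemma~\ref{lem:lists} with $C=Y$ and $t=\max\{\rho^1,\rho^2\}/(3M)$.
\item For $c\in Y$, $\nu\in\{1,2\}$ and $z\in Z_c=\{3Mk_c+3h\mid h=0,\dots,M-1\}$, define the \emph{slice}
\begin{gather*}
X'=\{p\mid\rho^\nu(p,c)\ge z+1\},\qquad Y'=\{p\mid\rho^\nu(p,c)\le z\},\\
U'=\{v\in U\setminus S_0\mid c\in\List(v),\ z<\rho^\nu(v,c)<z+3\}.
\end{gather*}
\item For each $c\in Y$, call $\Sep(j-1,k,X',Y',U')$ on all $M$ slices with $\nu=1$. Call $\Sep(j,k+1,X',Y',U')$ on one uniformly random slice with $\nu=2$. Skip calls with $U'=\emptyset$.
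\item Return the union of $S_0$ and the sets returned by these calls.
\end{enumerate}

\begin{lemma}\label{lem:sep}
Let $S$ be the output of $\Sep(j,k,X,Y,U)$. Every walk from $X$ to $Y$ with all vertices in $U\setminus S$ has length at least $M^j$. If $K^j\le N$, then the expected running time is polynomial, and $\Pr[v\in S]\le\lambda^{O(\lambda/\log K)}K^{k+3}\bar x(v)$ for all $v$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
If $2^i<\lambda$, take $S_i=\emptyset$. Otherwise let $j$ be maximal with $K^j\le2^i/\lambda$. Then $K^{j+2}\ge2^i$, so the truncation in $\rho_{j,0}$ has no effect, and $\rho_{j,0}\ge1$ on $X_i\times Y_i$. Moreover,
\[
M^j=\frac{K^j}{(24\lambda)^j}\ge\frac{2^i}{\lambda K(24\lambda)^{\lambda/\log K}}.
\]
By Lemma~\ref{lem:sep}, $\Sep(j,0,X_i,Y_i,V')$ therefore yields a $(\beta,\gamma)$-barrier with $\beta,\gamma\le K^3\lambda^{O(\lambda/\log K)}=2^{O(\sqrt{\lambda\log\lambda})}$. Lemma~\ref{lem:barriers} completes the proof.
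\end{proof}

\subsection{Overview of the polylogarithmic approximation for undirected graphs}\label{sec:overUndir}

Fix $i$ and let $L=2^i$. A \emph{cut} is a function $P\to\{0,1\}$, and it \emph{splits} $v$ if it is not constant on $P_v$. We will construct $L/\lambda^{O(1)}$ cuts that separate $X_i$ from $Y_i$. The barrier will consist of the vertices that are split by more than $3\lambda$ of them.

The level sets of $f_i^*$ would be ideal, but we only know the fractional function $L\mu_i$. Its level sets do not work: a vertex with $x_i(v)=\epsilon$ may be split by $\epsilon L$ of them, and we can afford to protect it only with probability about $\epsilon$.

We therefore pick a center $c$ and a width $T$, and write the arrival time as a sum of two parts. The \emph{near} part records its variation within about $T$ of the arrival time at $c$. It has no jumps much larger than $T$, so it poses a problem at a smaller scale. The \emph{far} part is the rest. Around $c$ it hardly changes across unprotected vertices, so its level sets can be located more precisely. We then replace the level set $\{\near+\far=\theta\}$ by a staircase and recurse on the two kinds of steps. The boundaries between the regions of different centers are themselves level sets, and we treat them by the same recursion.

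From now on the parameters are
\[
K=\lambda^3,\quad\eta=\lambda^{-3},\quad\delta=\lambda^{-10},\qquad
\tau_j=\lambda^8K^j,\quad H_j=\tau_j/\delta,\quad T_j=\lambda H_j .
\]
If $L<4\lambda^9$ we use the empty barrier. Otherwise let $m\ge0$ be maximal with $\tau_m\le L/(4\lambda)$. Note that $m\le\lambda/(3\log\lambda)$. Put $D=\lceil4\lambda/\log\lambda\rceil$.

\subsubsection*{Pieces}

We first describe the decomposition for the integral labeling $f=f_i^*$. For $j\in[m]$ and $c\in P$, define the \emph{filters}
\[
\varphi_{j,c}(z)=\frac1{1+N^5e^{-|z-f(c)|/T_j}},\qquad\bphi_{j,c}=1-\varphi_{j,c}.
\]
They satisfy $|\varphi_{j,c}'|=\varphi_{j,c}\bphi_{j,c}/T_j$ almost everywhere, $\varphi_{j,c}(f(c))\le N^{-5}$, and $\int_{\mathbb R}\bphi_{j,c}\le 2T_j(5\ln N+1)\le8\lambda T_j$. A \emph{weight} is a formal commutative product of filters.

A \emph{piece} $\sigma$ is a formal expression that describes a function $\Psi_\sigma$ on $[0,L]$, a weight $w_\sigma$, and a scale $j(\sigma)$. The initial pieces are $\main$, with $\Psi(z)=z$, weight $1$ and scale $m$, and $\ball_{j,c}$, with $\Psi=H_j\varphi_{j,c}$, weight $\varphi_{j,c}\bphi_{j,c}$ and scale $j$. For $1\le j\le j(\sigma)$, three \emph{operations} produce new pieces of scale $j$:
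\[
\begin{array}{lll}
\near_{j,c}\sigma: & \Psi(z)=\int_0^z\Psi_\sigma'\,\bphi_{j,c}, & w=w_\sigma\bphi_{j,c},\\[3pt]
\far_{j,c}\sigma: & \Psi=\Psi_\sigma-\Psi_{\near_{j,c}\sigma}, & w=w_\sigma\varphi_{j,c},\\[3pt]
\act_j\sigma: & \Psi=H_jw_\sigma, & w=w_\sigma .
\end{array}
\]
If $\sigma$ uses at most $D$ operations, then $w_\sigma$ has at most $D+2\le\lambda$ factors. Each of them has logarithmic derivative at most $1/T_{j(\sigma)}$ in absolute value. This gives the first of the following inequalities, and the second follows by induction:
\begin{equation}\label{eq:smooth}
H_{j(\sigma)}|w_\sigma'|\le w_\sigma,\qquad|\Psi_\sigma'|\le w_\sigma .
\end{equation}

\subsubsection*{The relaxation}

There are too many pieces to include them all. We select some of them with the help of an estimate $\hat F_{j,c}(p)\in[0,1]$ of the numbers $\varphi_{j,c}(f(p))$, where $\hat F_{j,c}(c)\le N^{-5}$. For each $j\in[m]$ and each \emph{radius} $R\in\{1,\frac12,\frac14,\dots,N^{-5}\}$, apply Lemma~\ref{lem:lists} with $C=P$ and
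\[
t(p,c)=\lambda\bigl(\hat F_{j,c}(p)/R-2\bigr).
\]
This gives integers $k_{j,R,c}$ and lists $\List(p,j,R)$. Let $\Lambda(p)$ be the set of pairs $(j,c)$ such that $c=p$ or $c\in\List(p,j,R)$ for some $R$. For each $j$ it contains $O(\lambda^2)$ pairs.

A piece or weight is \emph{local to $p$} if all pairs $(j,c)$ occurring in it belong to $\Lambda(p)$. Let $\mathcal P$ be the set of pieces that use at most $D$ operations and are local to some point. Let $\mathcal W$ be the set of weights that have at most $D+3$ factors and are local to some point. Both sets have size at most $N\cdot O(\lambda^3)^{D+3}=N^{O(1)}$. All ball pieces belong to $\mathcal P$.

The variables and their intended values are
\[
\begin{array}{lll}
g_\sigma(p)\in\mathbb R & (\sigma\in\mathcal P,\ p\in P): & \Psi_\sigma(f(p)),\\[2pt]
a_w(p)\ge0 & (w\in\mathcal W,\ p\in P): & w(f(p)),\\[2pt]
y_w(v)\ge0 & (w\in\mathcal W,\ v\in V'): & x_i^*(v)\int_0^Lw,\\[2pt]
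F_{j,c}(p)\in[0,1] & (j\in[m],\ c,p\in P): & \varphi_{j,c}(f(p)).
\end{array}
\]
We write $a_\sigma$ and $y_\sigma$ for $a_{w_\sigma}$ and $y_{w_\sigma}$. The \emph{activity} $a_\sigma$ bounds the change of $g_\sigma$ across unprotected vertices, and $y_\sigma$ accounts for protected ones. We impose the following constraints whenever all variables in them exist.
\begin{enumerate}[label=(L\arabic*),itemsep=1pt]
\item $g_{\main}=L\mu_i$,\quad $a_1=1$,\quad $y_1=Lx_i$.
\item $a_w=a_{w\varphi_{j,c}}+a_{w\bphi_{j,c}}$,\quad $y_w=y_{w\varphi_{j,c}}+y_{w\bphi_{j,c}}$.
\item $g_\sigma=g_{\near_{j,c}\sigma}+g_{\far_{j,c}\sigma}$,\quad $g_{\act_j\sigma}=H_ja_\sigma$,\quad $g_{\ball_{j,c}}=H_jF_{j,c}$.
\item $a_{\varphi_{j,c}}=F_{j,c}$,\quad $F_{j,c}(c)\le N^{-5}$,\quad $y_{\bphi_{j,c}}\le8\lambda T_jx_i$.
\item For $v\in V'$ and $p,p'\in P_v$, both $|g_\sigma(p)-g_\sigma(p')|$ and $H_{j(\sigma)}|a_\sigma(p)-a_\sigma(p')|$ are at most $2a_\sigma(p)+y_\sigma(v)$.
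\end{enumerate}
The relaxation consists of~\eqref{eq:base} and one such system for each $i$. The intended values satisfy (L1)--(L4) by definition and by the properties of the filters. Constraint (L5) follows from~\eqref{eq:smooth}. If $x_i^*(v)=1$, both quantities are at most $\int_0^Lw_\sigma$. If $x_i^*(v)=0$, then $|f(p)-f(p')|\le1$ by~\eqref{eq:lip}, and $w_\sigma$ changes by a factor of at most $2$ on a unit interval. This two-sided bound is where we need $G$ to be undirected.

We will often use that, by (L2), adding a factor to $w$ cannot increase $a_w$ or $y_w$.

\begin{lemma}\label{lem:fixpoint}
If $B\ge B_\OPT$, one can find in expected polynomial time estimates $\hat F$, the corresponding lists, and a solution to the resulting relaxation with $\|F-\hat F\|_\infty\le N^{-6}$.
\end{lemma}

We fix such a solution. The rounding uses only its constraints and the lists.

\subsubsection*{Staircase rounding}

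A \emph{call} $(j,\sigma,\theta)$, with $\sigma\in\mathcal P$, $0\le j\le j(\sigma)$ and $\theta\in\mathbb R$, returns a sequence of $K^j$ cuts. Each of them approximates the \emph{exact cut}, which has value $1$ at $p$ if and only if $g_\sigma(p)\ge\theta$. A call with $j=0$ returns the exact cut.

A call with $j\ge1$ makes further calls through queries. A \emph{query} $(j',\sigma',\theta',\Delta)$, with $j'\in\{j-1,j\}$, makes $K^{j-j'}$ independent calls $(j',\sigma',\theta'+\zeta\Delta)$, each with its own uniform $\zeta\in[0,1]$. It concatenates their results into a sequence of $K^j$ cuts. The \emph{level query} ``$q\ge t$?'' with \emph{nominal value} $t_0$ is the query
\[
(j-1,\ \sigma',\ H_jt,\ \tau_jt_0),
\]
where $\sigma'=\act_j\sigma''$ if $q=a_{\sigma''}$, and $\sigma'=\ball_{j,c}$ if $q=F_{j,c}$. In both cases $g_{\sigma'}=H_jq$ and $a_{\sigma'}\le q$. We will always have $t_0\le t\le6t_0$.

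\medskip\noindent\textbf{Algorithm for the call $(j,\sigma,\theta)$ with $j\ge1$.}
Draw $\xi\in[1,2]$ and $u\in[0,1]$ uniformly and independently. The value of the $h$-th cut at $p$ is the output of the steps below. There, the answer to a query is the value of its $h$-th cut at $p$, with $1$ meaning yes. The numbers $\xi,u$ and the results of the queries are shared by all $h$ and $p$; in particular, the call executes each query only once.
\begin{enumerate}[itemsep=2pt]
\item \emph{Estimate the activity.} For $b=1,\frac12,\dots,N^{-4}$, ask ``$a_\sigma\ge\xi b$?'' with nominal value $b$. Keep the first $b$ with answer yes.
\item \emph{Choose a center.} For $R=1,\frac12,\dots,N^{-5}$:
\begin{enumerate}[nosep]
\item Go through $c\in P$ in order and ask ``$F_{j,c}\ge(2+(k_{j,R,c}+\xi)/\lambda)R$?'' with nominal value $R$. Take the first $c$ with answer no.
\item Ask ``$a_{\far_{j,c}\sigma}\ge\xi\eta b$?'' with nominal value $\eta b$. If the answer is no, keep $c$ and go to step~3.
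\end{enumerate}
\item \emph{Follow the staircase.} Let $s=\tau_jb/4$. Let $\iota$ be the largest integer for which the \emph{near query} $(j-1,\near_{j,c}\sigma,(\iota+u)s,\eta s)$ has answer yes. Output the answer to the \emph{far query} $(j,\far_{j,c}\sigma,\theta-(\iota+u)s,\eta s)$.
\end{enumerate}
If a loop ends without success, or if a required piece is not in $\mathcal P$, we \emph{fall back} and output the value of the exact cut.

\medskip
The recursion is finite, since each query lowers $j$ or adds an operation. Its properties are summarized in the next two statements.

\begin{lemma}\label{lem:accuracy}
Every cut returned by the call $(j,\sigma,\theta)$ agrees with the exact cut at all points $p$ with $|g_\sigma(p)-\theta|>\tau_ja_\sigma(p)$. The cuts can be computed in expected polynomial time.
\end{lemma}

\begin{theorem}\label{thm:cuts}
Let $\theta$ be uniform in an interval of length at least $\tau_m$. A vertex $v\in V'$ is split by more than $3\lambda$ of the cuts returned by the call $(m,\main,\theta)$ with probability $O(\lambda^{28}x_i(v)+N^{-3})$.
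\end{theorem}

\subsubsection*{Summary of the algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Solve the relaxation by Lemma~\ref{lem:fixpoint}. For each $i$ with $L=2^i\ge4\lambda^9$, draw $\theta$ uniformly from the middle third of $[(i-1)L/\lambda,\,iL/\lambda]$ and make the call $(m,\main,\theta)$. Since $L/(3\lambda)>\tau_m$, Lemma~\ref{lem:accuracy} shows that all $K^m$ cuts are $0$ on $X_i$ and $1$ on $Y_i$. Let $S_i$ be the set of vertices in $V'$ that are split by more than $3\lambda$ of them.

Every cut splits some vertex of every walk from $X_i$ to $Y_i$. If the walk avoids $S_i$, its length is therefore at least $K^m/(3\lambda)\ge L/(12\lambda^{13})$. By Theorem~\ref{thm:cuts} and~\eqref{eq:base}, $\EE|S_i|=O(\lambda^{28}B2^i)$. We thus obtain $(O(\lambda^{28}),12\lambda^{13})$-barriers, and Lemma~\ref{lem:barriers} gives a solution with budget $O(\lambda^{41})B_\OPT$.
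\end{proof}

\section{Details on lists and barriers}\label{sec:barriers}

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Draw the $k_c$ independently with $\Pr[k_c\ge z]=2^{-z}$ for $z\in\mathbb Z_{\ge0}$. Fix $p$ and reveal the $k_c$ in order. Conditioned on $k_c\ge t(p,c)-3$, we have $k_c\ge t(p,c)$ with probability at least $1/8$. So each element that enters $\List(p)$ ends the list with probability at least $1/8$. Hence $\Pr[|\List(p)|>16\lambda]\le(7/8)^{16\lambda}\le N^{-3}$. Also $\Pr[k_c>3\lambda]\le N^{-3}$. All requirements thus hold with probability at least $1-2N^{-2}$, and we repeat until they do.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:barriers}]
Remove from $S_i$ every vertex $v$ with $\Out(v)\subseteq X_i$. The result is still a barrier. Indeed, if a walk from $X_i$ to $Y_i$ avoids the new set, then its part starting at its last point in $X_i$ avoids the old set. Let $S$ be the union of the new sets $S_i$.

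Let $v\in S$, and let $i$ be minimal with $v\in S_i$. We claim that $d_S(v)\ge2^{i-1}/\gamma$. This is clear for $i=1$. For $i>1$, pick $q\in\Out(v)\setminus X_i$. Then $\mu_{i-1}(q)\ge\mu_i(q)>(i-1)/\lambda$, so $q\in Y_{i-1}$. A path attaining $d_S(v)$ yields a walk from $\Out(r)\subseteq X_{i-1}$ to $q$ that avoids $S_{i-1}$, which proves the claim. It follows that
\[
|\{v\in S\mid d_S(v)\le t\}|\le\sum_{i:\,2^i\le2\gamma t}\beta B2^i\le4\beta\gamma Bt .
\]
Finally, suppose that $d_S(v)<\infty$ for some $v\in\Gamma\setminus S$. Then there is a walk of length at most $n\le\sqrt N<N/\gamma$ from $X_\lambda$ to $p_\Gamma\in Y_\lambda$ that avoids $S_\lambda$, a contradiction.
\end{proof}

\section{Missing details for directed graphs}\label{sec:dir}

In this section $K$ and $M$ are as in Section~\ref{sec:overDir}.

\begin{proof}[Proof of Lemma~\ref{lem:rho}]
The functional $\tp_a$ is monotone and subadditive, and it depends only on the distribution of its argument. The truncated differences satisfy the triangle inequality in every labeling of three points, which gives (i).

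Let $a=K^{-k}$, and let $Z$ be the truncated difference in the definition of $\rho_{j,k}$. In (ii) we have $Z\le1$ outside an event of probability at most $\bar x(v)$. Hence $\tp_a(Z)\le1+K^{j+2}\bar x(v)/a$.

For (iii), let $Z_1=\min\{Z,K^{j+1}\}$ and $Z_2=Z-Z_1$. Suppose that $\rho_{j-1,k}(p,q)<K/2$, that is, $\tp_a(Z_1)<K^j/2$. By subadditivity, $\tp_a(Z_2)>K^j/2$. Moreover, $\Pr[Z_2>0]\le\Pr[Z_1=K^{j+1}]\le a/K$, since otherwise $\tp_a(Z_1)\ge K^j$. Therefore
\[
\tp_{a/K}(Z)\ge\tp_{a/K}(Z_2)=K\tp_a(Z_2)>K^{j+1}/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
By the triangle inequality, $\rho^\nu\ge1$ on $X'\times Y'$, so all recursive calls are legal. Once $K^{k+3}\ge N$ we have $S_0=U$, and no further calls are made. For $K^j\le N$ the recursion depth is thus $O(\lambda/\log K)$.

We prove the length bound by induction over the recursion. For $j=0$ it holds because $X\cap Y=\emptyset$. Let $j\ge1$, and consider a walk from $X$ to $Y$ with all vertices in $U\setminus S$. Its vertices are its points $p_0,p_1,\dots$ other than the last one. By Lemma~\ref{lem:rho}(i),(ii) and the choice of $S_0$, each function $\rho^\nu(\cdot,c)$ decreases by at most $2$ per step.

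By Lemma~\ref{lem:rho}(iii), $t(p_0,c)\ge4\lambda\ge k_c+1$ for all $c\in Y$. Let $p_h$ be the first point with $t(p_h,c)\le k_c$ for some $c\in Y$, and fix such a $c$. This point exists because the walk ends in $Y$. Let $p_{h'}$ be the last earlier point with $t(p_{h'},c)\ge k_c+1$. Then $c$ belongs to the lists of $p_{h'},\dots,p_{h-1}$. Moreover, for some $\nu$ we have
\[
\rho^\nu(p_{h'},c)\ge3M(k_c+1)\qquad\text{and}\qquad\rho^\nu(p_h,c)\le3Mk_c .
\]
For each $z\in Z_c$, take the first point of $Y'$ after $p_{h'}$ and the last point of $X'$ before it. The subwalk between them has all its vertices in $U'$. For different $z$ these sets $U'$ are disjoint. If $\nu=1$, each of the $M$ subwalks has length at least $M^{j-1}$. If $\nu=2$, the subwalk in the sampled slice has length at least $M^j$. This proves the length bound.

A vertex is passed to at most $16\lambda$ calls of each kind. So the total number of calls is at most $n\lambda^{O(\lambda/\log K)}$, which is polynomial. The expected number of calls with $\nu=2$ that receive a given vertex is at most $16\lambda/M$. Suppose that the recursive calls satisfy the probability bound with a factor $\beta'$ in place of $\lambda^{O(\lambda/\log K)}$. Then
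\[
\Pr[v\in S]\le\Bigl(1+16\lambda\beta'+\frac{16\lambda}{M}K\beta'\Bigr)K^{k+3}\bar x(v)\le(1+400\lambda^2\beta')K^{k+3}\bar x(v),
\]
and the claim follows from the bound on the depth.
\end{proof}

\section{Missing details for undirected graphs}\label{sec:undir}

We now use the parameters of Section~\ref{sec:overUndir}.

\subsection*{Proof of Lemma~\ref{lem:fixpoint}}

Regard $F$ as one vector, over all $i$. It has at most $N^3$ coordinates. Its intended value $F^*$ does not depend on the lists, and it extends to a feasible solution for every choice of lists.

Start with $\hat F=0$. Compute the lists, and find a solution to the relaxation that minimizes $\|F-\hat F\|_2^2$. This is a convex quadratic program with rational data, so it can be solved in polynomial time~\cite{KTK}. If $\|F-\hat F\|_\infty\le N^{-6}$, stop. Otherwise, since $F$ is the projection of $\hat F$ onto a convex set containing $F^*$,
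\[
\|F-F^*\|_2^2\le\|\hat F-F^*\|_2^2-N^{-12}.
\]
Replace $\hat F$ by $F$, rounded down to multiples of $N^{-17}$, and repeat. The rounding changes the squared distance to $F^*$ by at most $2N^{-14}$, and $\hat F_{j,c}(c)\le N^{-5}$ still holds by (L4). The squared distance is initially at most $N^3$, so we stop within $2N^{15}$ rounds. (If a relaxation is infeasible or this bound is exceeded, then $B<B_\OPT$ and we try the next $B$.)\qed

\medskip
We record what this means for step~2(a). Fix $p,j,R$, and let $t_c=(2+(k_{j,R,c}+\xi)/\lambda)R$. Since $\hat F_{j,p}(p)\le R$, some center $c$ has $t(p,c)\le k_{j,R,c}$, and the first such center is the last element $c^*$ of $\List(p,j,R)$. As $N^{-6}\le R/(2\lambda)$, we have for every $\xi$
\begin{equation}\label{eq:scan}
\begin{aligned}
F_{j,c}(p)&\le7R&&\text{for }c\in\List(p,j,R),\\
F_{j,c}(p)&\le t_c-R/(2\lambda)&&\text{for }c=c^*,\\
F_{j,c}(p)&\ge t_c+R/(2\lambda)&&\text{for $c\notin\List(p,j,R)$ before $c^*$.}
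\end{aligned}
\end{equation}

\subsection*{Proof of Lemma~\ref{lem:accuracy}}

We use induction over the recursion; the case $j=0$ is trivial. A query $(j',\sigma',\theta',\Delta)$ is \emph{decided at $p$} if
\[
|g_{\sigma'}(p)-\theta'|>\Delta+\tau_{j'}a_{\sigma'}(p).
\]
By induction, its answer at $p$ then tells correctly whether $g_{\sigma'}(p)\ge\theta'$. A level query that is undecided at $p$ satisfies $|q(p)-t|\le\delta(t+q(p))$, and hence $|q(p)-t|\le3\delta t$.

Falling back is always correct, so suppose that step~3 is reached at $p$ with $b$ and $c$. We abbreviate $\near_{j,c}\sigma$ and $\far_{j,c}\sigma$ by $\near$ and $\far$. The answers in steps~1 and~2(b), together with $a_\sigma\le1$, give
\begin{equation}\label{eq:local}
b/2\le a_\sigma(p)\le5b,\qquad a_{\far}(p)\le3\eta b .
\end{equation}
Thus $\Delta+\tau_{j'}a_{\sigma'}(p)\le21\eta s$ for the near and far queries. By the choice of $\iota$, the number $e=g_{\near}(p)-(\iota+u)s$ lies in $[-21\eta s,\,s+21\eta s]$. By (L3),
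\begin{equation}\label{eq:stair}
g_{\far}(p)-\bigl(\theta-(\iota+u)s\bigr)=g_\sigma(p)-\theta-e .
\end{equation}
If $|g_\sigma(p)-\theta|>\tau_ja_\sigma(p)\ge2s$, then the right-hand side has the sign of $g_\sigma(p)-\theta$ and absolute value above $21\eta s$. So the far query is decided and the output is correct.

To evaluate one cut at one point $p$, we recurse only on queries that are undecided at $p$. Each of them requires one cut of one call. Random choices are stored for later evaluations, and their digits are generated when a comparison needs them.

Consider any call, with $\theta$ fixed. By~\eqref{eq:scan} and~\eqref{eq:local}, only $O(\lambda^2)$ level queries can be both asked and undecided. Each is undecided with probability $O(\delta\lambda)$ over $\xi$. Only $O(\lambda^2)$ pairs $(b,c)$ can reach step~3. For each of them, the expected number of undecided near and far queries is $O(\eta)$ over $u$. So the call recurses at most $O(1/\lambda)\le1/2$ times in expectation, and an evaluation involves at most two calls in expectation. There are at most $N^2$ evaluations.\qed

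\subsection*{Proof of Theorem~\ref{thm:cuts}}

Fix $v\in V'$ and a point $p\in P_v$. From now on $g$, $a$ and $F$ are evaluated at $p$, the variables $y$ are evaluated at $v$, and $x=x_i(v)$. We first determine which calls can affect whether $v$ is split. We then show that these calls are unlikely to include one that sees a large jump at $v$. Finally, we show that the remaining calls split $v$ only $O(\lambda)$ times.

\subsubsection*{One level of the recursion}

A query is \emph{closed} if it is decided at all points of $P_v$, with the same answer. Otherwise it is \emph{open}. A call $(j,\sigma,\theta)$ is open or closed according to the same definition with $\Delta=0$. By Lemma~\ref{lem:accuracy}, no cut of a closed call or query splits $v$. By (L5), both $g_{\sigma'}$ and $\tau_{j'}a_{\sigma'}$ differ on $P_v$ from their values at $p$ by at most $2a_{\sigma'}+y_{\sigma'}$. Hence an open query satisfies
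\begin{equation}\label{eq:open}
|g_{\sigma'}-\theta'|\le\Delta+2\tau_{j'}a_{\sigma'}+2y_{\sigma'} .
\end{equation}

Let $\sigma\in\mathcal P$ be local to $p$. For $j\ge1$, a radius $R$ is \emph{admissible} for $(j,\sigma)$ if $R=1$, or if
\[
a_{w_\sigma\varphi_{j,c}}\ge\eta a_\sigma/6\quad\text{for some }c\in\List(p,j,2R).
\]
The pair $(j,\sigma)$, and every call $(j,\sigma,\theta)$, is \emph{calm} if
\begin{enumerate}[nosep,label=(C\arabic*)]
\item $y_\sigma\le K^ja_\sigma$,
\item $a_\sigma\ge3N^{-4}$, and
\item $j=0$, or every admissible radius satisfies $R\ge\lambda^2x/\delta$.
\end{enumerate}

Consider a calm call with $j\ge1$, and fix $\theta,\xi,u$. A \emph{run} is an execution of steps~1--3 in which the closed queries receive their common answer on $P_v$ and the open queries receive arbitrary answers. We will see that no run falls back. The output is then a Boolean function of the answers to the open queries. An open query is \emph{live} if this function depends on its answer.

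\begin{lemma}\label{lem:step}
Let $(j,\sigma)$ be calm with $j\ge1$, where $\sigma$ uses at most $D-2$ operations. Then no run falls back. There are $O(\lambda^2)$ live queries, and each of them has $a_{\sigma'}/\Delta=O(1/(\eta\tau_j))$. Moreover, there are coefficients $\omega(j',\sigma')\ge0$ such that for every measurable $\psi\ge0$,
\begin{equation}\label{eq:transfer}
\int_{\mathbb R}\EE_{\xi,u,\zeta}\Bigl[\sum_{\text{live }(j',\sigma',\theta',\Delta)}\psi(\theta'+\zeta\Delta)\Bigr]d\theta\ \le\ \omega(j',\sigma')\int_{\mathbb R}\psi ,
\end{equation}
where the sum is over the live queries with the given $j'$ and $\sigma'$. The only nonzero coefficients are the following, where $(j,c)\in\Lambda(p)$.
\begin{enumerate}[nosep,label=(\roman*)]
\item The pairs $(j-1,\near_{j,c}\sigma)$ and $(j,\far_{j,c}\sigma)$ have the same coefficient $\pi_c$, and $\sum_c\pi_c\le1+O(\eta)$. If $\pi_c>0$, then $a_{\far_{j,c}\sigma}\le6\eta a_\sigma$.
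\item The coefficients of $(j-1,\act_j\sigma)$ and of all $(j-1,\act_j\far_{j,c}\sigma)$ sum to $O(\lambda^{-5})$.
\item The coefficient of $(j-1,\ball_{j,c})$ is a sum of terms $O(\delta\lambda a_\sigma/R)$, one for each admissible $R$ with $c\in\List(p,j,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The course of a run.} By~\eqref{eq:open}, an open level query with $y_{\sigma'}=O(\tau_j(q+t))$ satisfies
\begin{equation}\label{eq:openlevel}
|q-t|=O(\delta t).
\end{equation}
By (C1) this applies in step~1. With (C2), step~1 therefore finds some $b$, and $b/2\le a_\sigma\le5b$.

Suppose that step~2 is at an admissible radius $R$, as it is initially. By (L4) and (C3),
\[
y_{\ball_{j,c}}\le8\lambda T_jx=8\lambda^2H_jx\le8\tau_jR,
\]
so~\eqref{eq:openlevel} applies in step~2(a). By~\eqref{eq:scan}, this step stops at some $c\in\List(p,j,R)$, and all open queries asked in it concern centers in this list. In step~2(b) we have $y_{\sigma'}\le y_\sigma\le5K^jb\le\tau_j\eta b$, so~\eqref{eq:openlevel} applies again. The answer yes implies $a_{\far_{j,c}\sigma}\ge\eta a_\sigma/6$. This is impossible for $R=N^{-5}$, by (C2) and $a_{\far_{j,c}\sigma}\le F_{j,c}\le7R$. For larger $R$ it makes $R/2$ admissible.

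All required pieces are in $\mathcal P$. Hence every run reaches step~3, and~\eqref{eq:local} holds. By~\eqref{eq:open} and (C1), the open near and far queries of this step satisfy $|g_{\sigma'}-\theta'|=O(\eta s)$. In particular, for each pair $(b,c)$ that is reached, at most one near query and one far query are open. There are $O(1)$ possible values of $b$ and $O(\lambda^2)$ possible pairs $(R,c)$, which bounds the number of live queries. The bound on $a_{\sigma'}/\Delta$ follows from~\eqref{eq:openlevel} and~\eqref{eq:local}.

\emph{Level queries.} In every run, \eqref{eq:stair} holds with $-O(\eta s)\le e\le s+O(\eta s)$. If $|g_\sigma-\theta|>\tau_ja_\sigma$, all runs thus have the same output, and no query is live. So in~\eqref{eq:transfer} we may restrict $\theta$ to an interval of length $2\tau_ja_\sigma$. As $\xi$ varies, the threshold $\theta'$ of a query in step~1, 2(a) or 2(b) is uniform in an interval of length $H_jb$, $H_jR/\lambda$ or $H_j\eta b$, respectively. Adding $\zeta\Delta$ does not increase the maximum density. Since $b=\Theta(a_\sigma)$ for live queries, one query contributes $O(\delta)$, $O(\delta\lambda a_\sigma/R)$ or $O(\delta/\eta)$ to its coefficient. This gives (ii) and (iii).

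\emph{Near and far queries.} Call $(b,c)$ \emph{possible} if some run enters step~3 with it. This depends only on $\xi$. Only $O(\lambda^2)$ level queries can be both asked and open, and each satisfies~\eqref{eq:openlevel} with probability $O(\delta\lambda)$. If none of them does, then exactly one pair is possible. Otherwise $O(\lambda^2)$ pairs are possible. The expected number of possible pairs is therefore $1+O(\delta\lambda^5)$.

Fix $\xi$ and a possible pair $(b,c)$. To prove (i), it remains to show that its near queries and its far queries each contribute at most $(1+O(\eta))\int\psi$. Let $\bar\psi(z)=\EE_\zeta[\psi(z+\zeta\eta s)]$, so that $\int\bar\psi=\int\psi$.

Suppose that the near query with threshold $\theta'=(\iota+u)s$ is live. Changing its answer switches between the far queries with indices $\iota$ and $\iota-1$, and these must be able to give different answers. So $g_{\far}$ lies within $O(\eta s)$ of $[\theta-\theta',\,\theta-\theta'+s]$. For given $\theta'$, this confines $\theta$ to an interval of length $(1+O(\eta))s$. The contribution is at most
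\[
(1+O(\eta))\,s\ \EE_u\sum_{\iota\in\mathbb Z}\bar\psi((\iota+u)s)=(1+O(\eta))\int\psi .
\]

Suppose that the far query with index $\iota$ is live. Then it is asked in some run, so $(\iota+u)s$ lies within $O(\eta s)$ of $[g_{\near}-s,\,g_{\near}]$. This condition does not involve $\theta$, and in expectation over $u$ it holds for $1+O(\eta)$ indices. Each of them contributes at most $\int\bar\psi(\theta-(\iota+u)s)\,d\theta=\int\psi$.

The last assertion in (i) follows from~\eqref{eq:local}.
\end{proof}

\subsubsection*{Summing over the recursion}

A \emph{chain} is a sequence of pairs that starts with $(m,\main)$, in which every pair but the last is calm and is followed by a pair with positive coefficient. Steps that do not lower $j$ are called \emph{far steps}.

All pieces in a chain are local to $p$. The activity is at most $1$, no operation increases it, and a far step multiplies it by at most $6\eta$. By (C2), a calm piece in a chain therefore has at most $2\lambda/\log\lambda$ operations from far steps. It has at most $2m$ other operations, and so at most $D-2$ in total. Thus, by induction, Lemma~\ref{lem:step} applies along every chain. A chain has at most $D$ consecutive far steps, and at most $(m+1)(D+1)\le\lambda^2$ steps.

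The \emph{value} of a chain is the product of its coefficients. Let $\kappa(j,\sigma)$ be the total value of the chains ending in $(j,\sigma)$.

A \emph{load} is a function $\ell\ge0$ on the weights local to $p$ with at most $D+2$ factors, such that $\ell(w)=\ell(w\varphi_{j,c})+\ell(w\bphi_{j,c})$ whenever all terms are defined. We write $\ell(\sigma)=\ell(w_\sigma)$. By (L2), the maps sending $w$ to $a_w$, $y_w$, $a_{w\varphi_{j,c}}$ and $y_{w\bphi_{j,c}}$ are loads for all $(j,c)\in\Lambda(p)$.

\begin{lemma}\label{lem:loads}
The following hold for every $j$, where (ii) is for $j\ge1$.
\begin{enumerate}[nosep,label=(\roman*)]
\item $\sum_\sigma\kappa(j,\sigma)\ell(\sigma)=O(\lambda)\,\ell(1)$ for every load $\ell$.
\item For every radius $R$, the sum of $\kappa(j,\sigma)a_\sigma$ over all $\sigma$ such that $R$ is admissible for $(j,\sigma)$ is $O(\lambda^5R)$.
\item $\sum_\sigma\kappa(j,\sigma)y_\sigma=O(\lambda^{27}K^jx)$.
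\end{enumerate}
Moreover, $\sum_{j,\sigma}\kappa(j,\sigma)\le N$.
\end{lemma}

\begin{proof}
Let $I_j(\ell)$ be the part of the sum in (i) that comes from chains not ending in a far step. We show by downward induction on $j$ that
\begin{equation}\label{eq:inflow}
I_j(\ell)\le(1+1/\lambda)^{m-j}\ell(1)\le3\ell(1)\qquad\text{for all loads }\ell .
\end{equation}
Clearly $I_m(\ell)=\ell(1)$. Assume~\eqref{eq:inflow} for $j$. Let $U_d$ be the part of the sum in (i) from chains that end in exactly $d$ consecutive far steps, so $U_0=I_j(\ell)$. Let $U'_d$ be the contribution to $I_{j-1}(\ell)$ of their extensions by a near piece. By Lemma~\ref{lem:step}(i) and the additivity of $\ell$,
\[
U_d'+U_{d+1}\le(1+O(\eta))\,U_d .
\]
Since $d\le D<\lambda$, this gives
\begin{equation}\label{eq:telescope}
\sum_dU_d=O(\lambda)\,I_j(\ell),\qquad\sum_dU'_d\le(1+O(\lambda^{-2}))\,I_j(\ell).
\end{equation}
This proves (i) for $j$.

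Item (ii) for $R=1$ follows from (i) with the load $a_w$. If $R<1$ is admissible, then
\[
a_\sigma\le\frac6\eta\sum_{c\in\List(p,j,2R)}a_{w_\sigma\varphi_{j,c}} .
\]
We apply (i) to these $O(\lambda)$ loads. Each has $\ell(1)=F_{j,c}=O(R)$ by~\eqref{eq:scan}, and (ii) follows.

By (ii) and Lemma~\ref{lem:step}(iii), the chains whose last step goes from scale $j$ to a ball piece have total value
\begin{equation}\label{eq:balls}
\sum_R\ \sum_{c\in\List(p,j,R)}O(\delta\lambda/R)\cdot O(\lambda^5R)=O(\delta\lambda^8)=O(\lambda^{-2}).
\end{equation}
They contribute $O(\lambda^{-2})\ell(1)$ to $I_{j-1}(\ell)$. By Lemma~\ref{lem:step}(ii) and~\eqref{eq:telescope}, steps to $\act$ pieces contribute $O(\lambda^{-4})I_j(\ell)$. Altogether,
\[
I_{j-1}(\ell)\le(1+O(\lambda^{-2}))I_j(\ell)+O(\lambda^{-2})\ell(1),
\]
which proves~\eqref{eq:inflow} for $j-1$.

For (iii) we estimate the near pieces differently, using that all pieces share the same $O(\lambda^2)$ centers. For each center $c$, apply (i) to the load $y_{w\bphi_{j,c}}$, which has $\ell(1)\le8\lambda T_jx$ by (L4). As $\pi_c\le2$, the near pieces contribute $O(\lambda^4T_jx)$ to $I_{j-1}(y)$. The ball pieces contribute $O(T_jx)$ by~\eqref{eq:balls} and (L4). The $\act$ pieces contribute $O(\lambda^{-4})I_j(y)\le I_j(y)/(2K)$. Thus
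\[
I_{j-1}(y)\le O(\lambda^4T_jx)+\frac{I_j(y)}{2K},\qquad I_m(y)=Lx\le T_{m+1}x .
\]
Since $T_{j+1}=KT_j$, induction gives $I_j(y)=O(\lambda^4T_{j+1}x)$. Now (iii) follows from~\eqref{eq:telescope} and $T_{j+1}=\lambda^{22}K^j$.

Finally, by~\eqref{eq:balls}, the chains ending in an initial piece have total value at most $2$. Every chain extends such a chain by at most $D$ steps to non-initial pieces. The coefficients of these steps out of any one pair sum to at most $3$. So the total value of all chains is at most $2\cdot3^{D+1}\le N$.
\end{proof}

\subsubsection*{Counting the cuts that split $v$}

The \emph{live tree} of a call is defined recursively. It is empty if the call is closed. Otherwise it has the call as its root. If the call is calm and $j\ge1$, we attach the live trees of all calls made by its live queries. A \emph{failure} is a call in the live tree that is not calm. Let $Z$ be the number of calm calls with $j=0$ in the live tree whose cut splits $v$.

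If there is no failure, then at most $Z$ cuts of the root split $v$. Indeed, if the $h$-th cut of a calm call with $j\ge1$ splits $v$, then so does the $h$-th cut of one of its live queries, and the claim follows by induction. Theorem~\ref{thm:cuts} therefore follows from the next two lemmas. They concern the live tree of the call $(m,\main,\theta)$ in that theorem.

\begin{lemma}\label{lem:failures}
The expected number of failures is $O(\lambda^{28}x+N^{-3})$.
\end{lemma}

\begin{proof}
The threshold of the root has density at most $1/\tau_m$, and a query makes $K^{j-j'}$ calls. Apply~\eqref{eq:transfer} along each chain. It shows that the expected number of calls $(j,\sigma,\theta')$ in the live tree with $\theta'$ in a given interval $A$ is at most
\[
K^{m-j}\kappa(j,\sigma)|A|/\tau_m=\kappa(j,\sigma)|A|/\tau_j .
\]
By~\eqref{eq:open}, the thresholds of open calls lie in an interval of length $4(\tau_ja_\sigma+y_\sigma)$. So the expected number of failures is at most
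\[
4\sum_{(j,\sigma)\text{ not calm}}\kappa(j,\sigma)\bigl(a_\sigma+y_\sigma/\tau_j\bigr).
\]
If (C1) fails, then $a_\sigma+y_\sigma/\tau_j\le2y_\sigma/K^j$. By Lemma~\ref{lem:loads}(iii), these pairs contribute $O(\lambda^{27}x)$ for each $j$.

If (C1) holds, then $a_\sigma+y_\sigma/\tau_j\le2a_\sigma$. Among these pairs, those violating (C2) contribute $O(N^{-4})\cdot N$ in total. Those violating (C3) have an admissible radius $R<\lambda^{12}x$. Summing Lemma~\ref{lem:loads}(ii) over these radii, they contribute $O(\lambda^{17}x)$ for each $j$. There are at most $\lambda$ values of $j$.
\end{proof}

\begin{lemma}\label{lem:moment}
$\EE[2^Z]\le2$. In particular, $\Pr[Z>3\lambda]\le2N^{-3}$.
\end{lemma}

\begin{proof}
For a pair $(j,\sigma)$ in a chain, let $\psi_{j,\sigma}(\theta)=\EE[2^Z]-1$, where $Z$ refers to the live tree of the call $(j,\sigma,\theta)$. This is zero if the pair is not calm. Let $\nu\le\lambda^2$ be the largest number of steps by which a chain can continue from $(j,\sigma)$. We show by induction on $\nu$ that
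\begin{equation}\label{eq:moment}
\int_{\mathbb R}\psi_{j,\sigma}\le6(1+\lambda^{-2})^\nu K^ja_\sigma\le17K^ja_\sigma .
\end{equation}
We may assume that $(j,\sigma)$ is calm. If $j=0$, then by (L5) and (C1) the exact cut splits $v$ only if $|\theta-g_\sigma|\le3a_\sigma$. This gives~\eqref{eq:moment}.

Let $j\ge1$. Given $\theta,\xi,u$, the set of live queries is fixed, and the calls they make are independent. Hence $\EE[2^Z\mid\xi,u]\le e^Q$, where
\[
Q=\sum_{\text{live }(j',\sigma',\theta',\Delta)}K^{j-j'}\,\EE_\zeta\bigl[\psi_{j',\sigma'}(\theta'+\zeta\Delta)\bigr].
\]
By induction and Lemma~\ref{lem:step}, each term is at most $17K^ja_{\sigma'}/\Delta=O(K^j/(\eta\tau_j))=O(\lambda^{-5})$. There are $O(\lambda^2)$ terms, so $Q=O(\eta)$ and $e^Q-1\le(1+O(\eta))Q$. We integrate over $\theta$ and use~\eqref{eq:transfer} and induction to get
\[
\int\psi_{j,\sigma}\le(1+O(\eta))\cdot6(1+\lambda^{-2})^{\nu-1}K^j\sum_{(j',\sigma')}\omega(j',\sigma')\,a_{\sigma'} .
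\]
In the last sum, the near and far pieces contribute at most $(1+O(\eta))a_\sigma$ by (L2). The $\act$ pieces contribute $O(\lambda^{-5})a_\sigma$. The ball pieces contribute $O(\delta\lambda^3)a_\sigma$, because $a_{\ball_{j,c}}\le F_{j,c}\le7R$ for $c\in\List(p,j,R)$. The total loss is a factor $1+O(\eta)\le1+\lambda^{-2}$, which proves~\eqref{eq:moment}.

For the root, $\EE[2^Z]\le1+17K^m/\tau_m\le2$. Markov's inequality gives the tail bound.
\end{proof}

This completes the proof of Theorem~\ref{thm:cuts}, and with it that of Theorem~\ref{thm:undirected}.

\appendix

\section{The integrality gap of the natural LP}\label{apx:gap}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $k$ be even. A \emph{block} is an independent set of $k^3$ vertices, and a \emph{gate} is an independent set of $k^2$ vertices. To \emph{join} two sets is to add all edges between them. A \emph{row} is a sequence of blocks in which consecutive blocks are joined.

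Join $r$ to the first block of a row of $k^2$ blocks, and call the last block $J_0$. Add blocks $J_1,\dots,J_{k^2}$. Connect $J_{h-1}$ to $J_h$ in two ways: by a gate joined to both, and by a row of $k$ new blocks whose two ends are joined to $J_{h-1}$ and $J_h$, respectively. Let $\Gamma=J_{k^2}$. The graph has $\Theta(k^6)$ vertices.

For the LP, give each gate vertex a total value of $2/k^2$, spread evenly over the first $k^2$ steps. Give each terminal a total value of $1$, spread evenly over the first $k^3/2$ steps. This uses budget $4$. A path from $r$ to $\Gamma$ with at least $k^2/2$ gate vertices is covered by them. Any other such path traverses more than $k^2/2$ rows of $k$ blocks. It thus has length at least $k^3/2$ and is covered by its terminal.

Now consider an integral strategy with $B\le k/5$. It protects fewer than $k^3$ vertices in the first $4k^2$ steps. By then no block, and fewer than $k$ gates, are completely protected. So there is a path from $r$ to $\Gamma$ of length at most $k^2+2k^2+k\cdot k=4k^2$ on which no vertex is protected during these steps, and a terminal burns. Hence $B_\OPT>k/5=\Omega(n^{1/6})$.
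\end{proof}

\end{document}
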